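\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}

\title[Asymmetric Burgers vortices]{Global stability and non-uniqueness of asymmetric Burgers vortices}
\author{Claude}
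\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a viscous vortex stretched by a linear straining flow with asymmetry parameter $\lambda\in[0,1)$. For $\lambda=0$, the Burgers vortex attracts every two-dimensional solution with the same circulation, and this has been expected to hold for all $\lambda$. We prove it for every $\lambda<1$ once the circulation is large, and for every circulation if $\lambda$ is small, with the optimal exponential rate for localized data. We also prove that it is false in general: for $\lambda$ close to $1$, there is a range of circulations with at least three Burgers vortices. Both results rest on an entropy whose confining potential is fitted to the deformed vortex.
\end{abstract}

\maketitle

\section{Introduction}
We prove results on global stability, and on its failure, for steady solutions of the following vorticity equation in $\R^2$:
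\begin{equation}\label{eq:main}
\partial_t\omega+(K*\omega)\cdot\nabla\omega=L_\lambda\omega:=\Delta\omega+\nabla\cdot(\omega\,Ax).
\end{equation}
Here $K(x)=x^\perp/(2\pi|x|^2)$ is the Biot--Savart kernel, $x^\perp=(-x_2,x_1)$, and
\[
A=\operatorname{diag}(a,b),\qquad a=\frac{1+\lambda}2,\qquad b=\frac{1-\lambda}2,\qquad 0\le\lambda<1 .
\]
The circulation $\alpha=\int\omega\dd x$ is conserved, and $|\alpha|$ is the Reynolds number. A steady solution in $L^1\cap L^\infty$ is called a \emph{Burgers vortex}.

Equation \eqref{eq:main} is the three-dimensional Navier--Stokes system for velocity fields of the form $(-ax_1,-bx_2,x_3)+(u(t,x_1,x_2),0)$. Its steady states model the vortex tubes seen in turbulence \cite{B,MKO}. The ambient strain in such flows is generally not axisymmetric, which has led to formal and numerical studies of the case $\lambda>0$, see \cite{RS,MKO,PP}.

For $\lambda=0$, the Burgers vortex is $\alpha G$ with $G(x)=\frac1{4\pi}e^{-|x|^2/4}$. Gallay and Wayne \cite{GW05} proved that it attracts every integrable solution with circulation $\alpha$. In particular, it is unique. For $\lambda>0$ no formula is available. Existence, local uniqueness and local stability were obtained in \cite{GW07} for small $\lambda$ and all $\alpha$, and in \cite{GW06} for all $\lambda$ and small $|\alpha|$. Maekawa \cite{M09a,M09b} proved existence for all parameters, and constructed for large $|\alpha|$ a vortex with the expansion predicted by Moffatt, Kida and Ohkitani \cite{MKO}. These results, together with the local stability theory, are reviewed in \cite[Section 4]{GM}.

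In \cite[Section 1]{GM}, Gallay and Maekawa state the expectation that all existence, uniqueness and stability results for the axisymmetric vortex remain true for $\lambda>0$. To our knowledge, unconditional uniqueness and global stability have remained open, in particular at large Reynolds number. We prove both for every $\lambda<1$ and all large $|\alpha|$, and for small $\lambda$ and all $\alpha$. We then show that both fail for certain other parameters.

\subsection{Correcting the entropy}
Let $\omega=\alpha\rho$ with a probability density $\rho$, and put
\[
H(\rho)=\int\rho\log\frac\rho G\dd x,\qquad I(\rho)=\int\rho\,\Big|\nabla\log\frac\rho G\Big|^2\dd x,\qquad q(x)=\frac{x_1^2-x_2^2}4 .
\]
The nonlinearity conserves both $\int\rho\log\rho$ and $\int|x|^2\rho$, so that
\begin{equation}\label{eq:H}
\ddt H(\rho)=-I(\rho)-\lambda\int q\,\rho\dd x .
\end{equation}
For $\lambda=0$ this is the Lyapunov functional of \cite{GW05}. For $\lambda>0$, its minimizer $G$ is not steady, and $H$ is not monotone.

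We take the remedy from Parsch's work \cite{P} on a perturbed thin-film equation, where the entropy of Carrillo and Toscani \cite{CT} breaks down for the same reason. Parsch replaces the quadratic potential in that entropy by a uniformly convex one, which is read off from the perturbed steady state and continued quadratically far out. He then splits the entropy production into a dissipation and a remainder, and bounds the remainder by the dissipation.

In our problem, the expansion of \cite{MKO} predicts the steady profile $G\,(1-\frac\lambda\alpha\phi+\dots)$, with a function $\phi$ of quartic growth. We therefore use
\begin{equation}\label{eq:W}
\cL(\rho)=\int\rho\,\big(\log(4\pi\rho)+W\big)\dd x,\qquad W=\frac{|x|^2}4+\frac\lambda\alpha\,\chi\,\phi ,
\end{equation}
where $\chi$ is a cut-off at radius $\alpha^{1/5}$. The correction is small, but the transport term is of size $\alpha$, and their product cancels the last term of \eqref{eq:H} in the vortex core. What is left has the form $\ddt\cL=-I+\lambda\cR$.

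In contrast to \cite{P}, the parameter in front of the remainder is not small, and two further arguments are needed. First, we bound $\cR$ by $I$ only near $G$, on average over time intervals of length $O(1/\alpha)$, and up to an error $O(\alpha^{-2})$. For this we use the RAGE theorem, in the manner of Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ}. Second, we have to show that all solutions come close to $G$. The balance laws for the energy and for $\int x_1x_2\rho$ together force $\|\rho\|_2$ to be close to $\|G\|_2$ on average. This is the extremal value in the sharp smoothing estimate of Carlen and Loss \cite{CL}, and it singles out the Gaussian.

The non-uniqueness result is suggested by two observations from the physics literature. A strong vortex survives for a very long time even if the strain does not confine it \cite{MKO}. On the other hand, a strained vortex layer collapses into tubes only if it is strong enough \cite{LC,N}. For $\lambda$ near $1$, a given circulation can thus either be concentrated in a tube, or be spread over a long and weak layer.

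\subsection{Setting and main results}
The semigroup $e^{tL_\lambda}$ obeys the same short-time bounds as the heat semigroup, and the nonlinearity drops out of all $L^p$ estimates. Hence the classical theory \cite{BA,Br} applies to \eqref{eq:main}. For $\omega_0\in L^1$ there is a unique solution $\omega\in C([0,\infty);L^1)\cap C((0,\infty);L^\infty)$. It is smooth for $t>0$, it is bounded up to $t=0$ if $\omega_0$ is bounded, and its $L^1$ norm does not increase. Nash's argument gives, with an absolute constant $C$,
\begin{equation}\label{eq:nash}
\|\omega(t+1)\|_\infty\le C\|\omega(t)\|_1 .
\end{equation}

\begin{theorem}[Uniqueness and global stability]\label{thm:global}
There is $\lambda_0>0$, and for every $\lambda_1\in(0,1)$ there is $\alpha_1<\infty$, with the following property. Assume that
\[
\text{\rm(i)}\ \ \lambda\le\lambda_1\text{ and }|\alpha|\ge\alpha_1,\qquad\text{or}\qquad\text{\rm(ii)}\ \ \lambda\le\lambda_0\text{ and }\alpha\in\R .
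\]
Then there is exactly one Burgers vortex $\bar\omega$ with circulation $\alpha$. For every $\omega_0\in L^1(\R^2)$ with $\int\omega_0=\alpha$, the solution of \eqref{eq:main} satisfies $\|\omega(t)-\bar\omega\|_1\to0$ as $t\to\infty$.
\end{theorem}

\begin{theorem}[Optimal rate]\label{thm:rate}
In the situation of Theorem \ref{thm:global}, let $\alpha\ne0$ and let $e^{\nu|x|^2}\omega_0$ be bounded for some $\nu>0$. Put $x_0=\alpha^{-1}\int x\,\omega_0\dd x$. Then there is $C$, depending on $\lambda$ and $\omega_0$, such that
\[
\|\omega(t)-\bar\omega(\cdot-e^{-tA}x_0)\|_1\le Ce^{-3t/4},\qquad \|\omega(t)-\bar\omega\|_1\le Ce^{-(1-\lambda)t/2}\qquad(t\ge0).
\]
The second rate is exact whenever the second component of $x_0$ is not zero.
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{thm:three}
There is $\lambda_2<1$ such that for $\lambda_2<\lambda<1$ and
\[
\Big(\log\frac1{1-\lambda}\Big)^6\le|\alpha|\le(1-\lambda)^{-1/5},
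\]
there are at least three Burgers vortices with circulation $\alpha$. One is a tube, with $\|\omega/\alpha-G\|_1\le C/|\alpha|$ for an absolute constant $C$. Another is a layer, with $\sup_{x_2}\int(\omega/\alpha)\dd x_1\le\sqrt{2(1-\lambda)}$.
\end{theorem}

\begin{remark}
No condition on the sign or size of $\omega_0$ is imposed. Theorem \ref{thm:three} shows that $\alpha_1$ cannot be chosen independently of $\lambda_1$. Our thresholds come from compactness arguments and are not explicit. We do not determine the full set of parameters for which uniqueness holds, nor the stability of the three vortices, and we consider two-dimensional perturbations only.
\end{remark}

\subsection{Outline}
Section \ref{sec:entire} reduces the problem to positive solutions that exist for all $t\in\R$, and shows that these are close to $G$ for large $\alpha$. Section \ref{sec:potential} contains the averaging lemma and the construction of $W$. Theorems \ref{thm:global} and \ref{thm:rate} are proved in Section \ref{sec:conv}, and Theorem \ref{thm:three} in Section \ref{sec:three}.

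\subsection{Notation}
Integrals are over $\R^2$ unless indicated, and $(r,\theta)$ are polar coordinates. We write $\jx=(1+|x|^2)^{1/2}$ and $\|f\|_*=\int\jx^2|f|$. The function $f_{\ne}$ is $f$ minus its angular average. The space $\Sigma$, with $\|\zeta\|_\Sigma^2=\|\nabla\zeta\|_2^2+\|\jx\zeta\|_2^2$, embeds compactly into $L^2\cap L^4$. We put $Y=L^2(G\dd x)$ and $Y^1=H^1(G\dd x)$. The map $h\mapsto G^{1/2}h$ is an isomorphism from $Y^1$ onto $\Sigma$. We use the standard bounds
\begin{equation}\label{eq:BS}
\|K*f\|_\infty\le C\min\big\{\|f\|_1^{1/2}\|f\|_\infty^{1/2},\ \|f\|_1+\|f\|_4\big\},\qquad\|K*f\|_4\le C\|f\|_{4/3},
\end{equation}
as well as the logarithmic Sobolev inequality and the weighted Pinsker inequality \cite{BV},
\begin{equation}\label{eq:LSI}
H(\rho)\le I(\rho),\qquad\|\rho-G\|_*\le C\big(H(\rho)^{1/2}+H(\rho)\big).
\end{equation}
Whenever $\lambda_1$ has been fixed, we put $b_1=(1-\lambda_1)/2$ and let constants depend on $\lambda_1$. Since \eqref{eq:main} is invariant under $\omega\mapsto-\omega(t,-x_1,x_2)$, we assume $\alpha\ge0$ from now on.

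\section{Entire solutions at large circulation}\label{sec:entire}

\subsection{Reduction to entire solutions}
For $\omega=\alpha\rho$, equation \eqref{eq:main} becomes
\begin{equation}\label{eq:rho}
\partial_t\rho+\alpha\,(K*\rho)\cdot\nabla\rho=L_\lambda\rho .
\end{equation}
With $L_\lambda^*=\Delta-Ax\cdot\nabla$, its weak form is
\begin{equation}\label{eq:weak}
\ddt\int\varphi\rho=\int\rho\,L_\lambda^*\varphi+\alpha B_\varphi(\rho,\rho),
\end{equation}
where
\[
B_\varphi(f,g)=\frac12\iint K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)f(x)g(y)\dd x\dd y .
\]
This form is symmetric, and $B_\varphi(f,f)=\int f\,(K*f)\cdot\nabla\varphi$ vanishes if $f$ is radial. Moreover $B_{|x|^2}=0$.

Let $\cA_{\lambda,\alpha}$ be the set of solutions of \eqref{eq:rho} on $\R\times\R^2$ that are positive probability densities at each time and satisfy
\begin{equation}\label{eq:gauss}
\sup_{t,x}\,e^{\mu|x|^2}\big(|\rho|+|\nabla\rho|\big)<\infty\qquad\text{for every }\mu<b/2 .
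\end{equation}
This decay justifies the integrations by parts below. In identities such as \eqref{eq:H}, one first replaces $\rho$ by $\rho+\eps$ inside logarithms and powers. These identities then hold in integrated form, and hence for almost every $t$.

\begin{lemma}\label{lem:limit}
Let $\omega$ solve \eqref{eq:main} with $\omega_0\in L^1$ and circulation $\alpha\ge0$.
\begin{itemize}
\item[(a)] If $\alpha=0$, then $\omega(t)\to0$ in $L^1$. If $\alpha>0$, every sequence $t_k\to\infty$ has a subsequence along which $\omega(t_k)\to\alpha\rho(0)$ in $L^1$ for some $\rho\in\cA_{\lambda,\alpha}$.
\item[(b)] If $e^{\nu|x|^2}\omega_0$ is bounded for some $\nu>0$, and $\mu<b/2$, then $e^{\mu|x|^2}(|\omega|+|\nabla\omega|)$ is bounded on $[t_0,\infty)\times\R^2$ for some $t_0$.
\item[(c)] Every $\rho\in\cA_{\lambda,\alpha}$ satisfies $\int x\rho=0$, $\int|x|^2\rho\le2/b$ and $\rho\le C_\infty$, where $C_\infty$ is an absolute constant.
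\end{itemize}
\end{lemma}
\begin{proof}
The field $u=K*\omega$ is bounded for $t\ge s$, where $s=1$ in (a) and $s=0$ in (b). Regard \eqref{eq:main} as a linear Fokker--Planck equation. Then $\omega(t)$ is the superposition, with weight $\omega(s,y)\dd y$, of the laws of the diffusions $\mathrm dX=(u-AX)\dd t+\sqrt2\dd B$ with $X_s=y$. Variation of constants gives
\[
|X_t|\le e^{-b(t-s)}|y|+\|u\|_\infty/b+|\xi_t|,
\]
where $\xi_t$ is a centered Gaussian vector with covariance at most $1/b$. So the family $|\omega(t)|$, $t\ge s$, is tight. For $\mu<b/2$ we also get
\begin{equation}\label{eq:moment}
\mathbb E\,e^{\mu|X_t|^2}\le C\exp\big(Ce^{-2b(t-s)}|y|^2\big),
\end{equation}
with $C$ independent of $t$ and $y$. In case (b), it follows that $\int e^{\mu|x|^2}|\omega(t)|$ is bounded for large $t$. Interior parabolic estimates on cylinders of radius $\jx^{-1}$ turn this into pointwise bounds for $\omega$ and $\nabla\omega$, at the cost of a power of $\jx$. As $\mu<b/2$ is arbitrary, (b) follows.

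For (a), tightness and interior estimates give a subsequence along which $\omega(t_k+\cdot)$ converges in $C_{loc}(\R;L^1)$ to a bounded solution $\omega_\infty$. Apply \eqref{eq:moment} to bounded truncations of $e^{\mu|x|^2}$ and use dominated convergence in $y$. This gives $\sup_t\int e^{\mu|x|^2}|\omega_\infty(t)|<\infty$, and so $\omega_\infty$ satisfies \eqref{eq:gauss}. We conclude as in \cite{GW05}. The norm $\|\omega_\infty(t)\|_1$ is constant, whereas by the strong maximum principle it decreases strictly for a solution that changes sign. Hence $\omega_\infty=0$ if $\alpha=0$, and $\omega_\infty>0$ if $\alpha>0$.

Part (c) follows from \eqref{eq:nash} and from the relations $\ddt\int x\rho=-A\int x\rho$ and $\ddt\int|x|^2\rho\le4-2b\int|x|^2\rho$, since both moments are bounded on $\R$.
\end{proof}

We write $\cS_{\lambda,\alpha}$ for the set of steady elements of $\cA_{\lambda,\alpha}$. By (a), the Burgers vortices with circulation $\alpha>0$ are exactly the functions $\alpha\rho$ with $\rho\in\cS_{\lambda,\alpha}$. Part (a) also proves Theorem \ref{thm:global} for $\alpha=0$.

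\subsection{Selection of the Gaussian profile}
Fix $\lambda_1<1$ and let $\lambda\le\lambda_1$. Every $\rho\in\cA_{\lambda,\alpha}$ takes values in the set $\cK$ of probability densities with $\rho\le C_\infty$, $\int x\rho=0$ and $\int|x|^2\rho\le2/b_1$. The next lemma follows the argument of \cite{CL} and keeps track of the deficit.

\begin{lemma}\label{lem:CL}
Let $\rho\in\cA_{\lambda,\alpha}$ and $d(t)=\|G\|_2^2-\|\rho(t)\|_2^2$. Then $d\ge0$. For every $\eta>0$ there is $C_\eta$, depending only on $\eta$ and $\lambda_1$, such that
\[
\int_{t-1}^t\|\rho(s)-G\|_1\dd s\le\eta+C_\eta\,d(t).
\]
\end{lemma}
\begin{proof}
For $\rho\in\cK$ and $1\le p\le2$, put $f=\rho^p/\int\rho^p$ and
\[
D_p(\rho)=\frac1p\int\frac{|\nabla f|^2}f-\int f\log f+\log\frac p{4\pi}-2 .
\]
The logarithmic Sobolev inequality states that $D_p\ge0$. By Carlen's theorem \cite{C}, equality holds only if $f$ is a translate of $\frac p{4\pi}e^{-p|x|^2/4}$. Note also that $|\log\int\rho^p|\le C(p-1)$ on $\cK$, by the bound $\rho\le C_\infty$ and Jensen's inequality.

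We claim that
\begin{equation}\label{eq:stab}
\|\rho-G\|_1\le\eta+C_\eta D_p(\rho)\qquad\text{for }\rho\in\cK,\ 1\le p\le2 .
\end{equation}
It suffices to show that $D_{p_k}(\rho_k)\to0$ and $p_k\to p$ imply $\rho_k\to G$ in $L^1$ along a subsequence. Since $f_k\le C\rho_k$, the functions $\sqrt{f_k}$ are bounded in $L^\infty$ and in $\Sigma$. A subsequence converges to some $\sqrt f$, weakly in $\Sigma$ and almost everywhere. The entropies converge, because $|f_k\log f_k|\le Cf_k^{3/4}$ and the second moments are bounded. So $f$ is an optimizer, and $\rho_k$ converges in $L^1$ to a multiple of a translate of $G$. The constraints in $\cK$ identify the limit as $G$.

Now take $t=0$, and define $p(s)$ for $s\le0$ by $1-1/p=e^s/2$. Then $p(0)=2$, $p(-\infty)=1$ and $p'=p(p-1)$. From \eqref{eq:rho},
\[
\frac{\mathrm d}{\mathrm ds}\log\|\rho(s)\|_{p(s)}=\frac{p'}{p^2}\int f\log f+\frac{p-1}p\Big(1-\frac1p\int\frac{|\nabla f|^2}f\Big),
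\]
while $\frac{\mathrm d}{\mathrm ds}\log\|G\|_{p(s)}=\frac{p-1}p(\log\frac p{4\pi}-1)$. Both norms tend to $1$ as $s\to-\infty$. Subtracting and integrating gives
\[
\log\frac{\|G\|_2^2}{\|\rho(0)\|_2^2}=\int_{-\infty}^0e^sD_{p(s)}(\rho(s))\dd s .
\]
Thus $d(0)\ge0$. The left-hand side is at most $Cd(0)$, and \eqref{eq:stab} finishes the proof.
\end{proof}

For $R>0$ we measure the tail of $\rho$ by $\cT_R(\rho)=\frac14\int_{|x|>R}|x|^2|\rho|$. Use the inequality $\int g\rho\le H(\rho)+\log\int e^gG$ with $g=\frac{1-b_1}4|x|^2\mathbf 1_{|x|>R}$. Since $\lambda\le1-2b_1\le(1-b_1)^2$, this gives
\begin{equation}\label{eq:tail}
\lambda\,\cT_R(\rho)\le(1-b_1)H(\rho)+b_1^{-1}e^{-b_1R^2/4}.
\end{equation}

\begin{proposition}[Selection]\label{prop:select}
As $\alpha\to\infty$, we have $H(\rho(t))\to0$ uniformly in $\lambda\le\lambda_1$, $\rho\in\cA_{\lambda,\alpha}$ and $t\in\R$.
\end{proposition}
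\begin{proof}
With $z=x-y$, put
\[
E=\iint\log|z|\,\rho(x)\rho(y),\qquad\beta=\iint\frac{z_1^2-z_2^2}{|z|^2}\,\rho(x)\rho(y),\qquad m=\int x_1x_2\,\rho .
\]
The nonlinearity conserves $E$, and $\|G\|_2^2=\frac1{8\pi}$. Hence
\[
E'=4\pi\|\rho\|_2^2-\iint\frac{z\cdot Az}{|z|^2}\,\rho(x)\rho(y)=-4\pi d-\frac\lambda2\beta .
\]
By \eqref{eq:weak}, $m'=-m+\frac\alpha{4\pi}\beta$. We eliminate $\beta$ and use $|m|\le1/b_1$ to obtain
\begin{equation}\label{eq:energy}
4\pi\int_{t_-}^{t_+}d\dd t\le E(t_-)-E(t_+)+\frac{C(1+t_+-t_-)}\alpha\qquad(t_-<t_+).
\end{equation}
On $\cK$ we have $\big|\log|\cdot|*\rho\big|\le C\log(2+|x|)$. Therefore $|E(\rho)-E(G)|\le C\|\rho-G\|_1^{1/2}$, and $E$ is bounded.

Let $\eps>0$ and $\alpha\ge\ell\ge2$. By \eqref{eq:energy}, every interval of length $\ell-1$ contains a time with $d\le C/\ell$. If $\ell=\ell(\eps)$ is large, Lemma \ref{lem:CL} shows that every interval of length $\ell$ contains a time with $|E-E(G)|\le\eps$. Choose such times $t_-\in[t-\ell,t]$ and $t_+\in[t+2,t+2+\ell]$, and use \eqref{eq:energy} again. Since $d\ge0$, we get $4\pi\int_t^{t+2}d\le2\eps+C\ell/\alpha$. Thus $\int_t^{t+2}d\to0$ uniformly as $\alpha\to\infty$. Integrating the estimate of Lemma \ref{lem:CL} over $[t,t+2]$, we find that $\int_t^{t+1}\|\rho-G\|_1\to0$ uniformly.

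Finally, \eqref{eq:H}, \eqref{eq:LSI}, \eqref{eq:tail} and $\int_{|x|<R}qG=0$ give, for any $R$,
\[
\ddt H\le-b_1H+R^2\|\rho-G\|_1+b_1^{-1}e^{-b_1R^2/4}.
\]
As $H$ is bounded on $\cK$, we may integrate from $-\infty$. Let $\alpha\to\infty$ and then $R\to\infty$.
\end{proof}

\section{The corrected potential}\label{sec:potential}

\subsection{The linearized transport operator}
We have $K*G=\Omega\,x^\perp$, where $\Omega(r)=(1-e^{-r^2/4})/(2\pi r^2)$. The linearization of $(K*\rho)\cdot\nabla\rho$ at $G$ in the direction $Gh$ is $G\Lambda h$, with
\[
\Lambda h=\Omega\,\partial_\theta h-\tfrac12\,x\cdot K*(Gh)=\partial_\theta\big(\Omega h+\tfrac12\Delta^{-1}(Gh)\big).
\]
This operator preserves each angular Fourier mode of $Y$ and is bounded on it. It is skew-adjoint in $Y$, and its kernel is spanned by the radial functions and $x_1,x_2$, see \cite{GW05,M11} or \cite[Proposition 2.5]{DG}. It has no nonzero eigenvalue, see Lemma \ref{lem:eig}. An integration by parts and $B_{|x|^2}=0$ show that
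\begin{equation}\label{eq:lin}
2B_\varphi(G,f)=\int f\,\Lambda\varphi\qquad\text{for }\varphi\in C_c^\infty .
\end{equation}
Here $\Lambda\varphi$ is a bounded function, because
\begin{equation}\label{eq:radial}
|x\cdot(K*f)(x)|\le\int\frac{|y|\,|f(y)|}{|x-y|}\dd y .
\end{equation}

\begin{lemma}[Averaging]\label{lem:av}
For every $\eta>0$ there is $\tau>0$ with the following property. Let $h_k$ satisfy $\fint_0^\tau\|h_k\|_{Y^1}^2\dd s\le1$, and let $(h_k,x_i)_Y\to0$ in $L^2(0,\tau)$ for $i=1,2$. Assume that for each $\varphi\in C_c^\infty$ there are $\ell_k\in H^1(0,\tau)$ with
\[
\ell_k-(h_k,\varphi)_Y\to0\quad\text{and}\quad\ell_k'-(h_k,\Lambda\varphi)_Y\to0\qquad\text{in }L^2(0,\tau).
\]
Then $\limsup_k\fint_0^\tau\|(h_k)_{\ne}\|_Y^2\dd s\le\eta$.
\end{lemma}
\begin{proof}
Since $Y^1\subset Y$ is compact, there is an orthogonal projection $\Pi$ of finite rank with $\|g-\Pi g\|_Y^2\le\frac\eta2\|g\|_{Y^1}^2$. On $(\ker\Lambda)^\perp$, the spectrum of $\Lambda$ is purely continuous. The RAGE theorem \cite[Theorem XI.115]{ReS} states that then $\fint_0^\tau\|\Pi e^{-s\Lambda}g\|_Y^2\dd s\to0$ as $\tau\to\infty$, uniformly on the unit ball of this subspace. Choose $\tau$ so that these averages are at most $\eta/2$.

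Pass to a subsequence that realizes the upper limit and converges weakly in $L^2(0,\tau;Y^1)$ to some $h$. The $\ell_k$ are bounded in $H^1(0,\tau)$, so $(h_k,\varphi)_Y$ converges strongly in $L^2(0,\tau)$. By density this holds for all $\varphi\in Y$. Together with the compact embedding, it gives $h_k\to h$ in $L^2(0,\tau;Y)$. The limit satisfies $\frac{\mathrm d}{\mathrm ds}(h,\varphi)_Y=(h,\Lambda\varphi)_Y$. Solving mode by mode, we find $h_{\ne}(s)=e^{-s\Lambda}g$ with $g\perp\ker\Lambda$ and $\|g\|_Y\le1$. Since $\|h_{\ne}\|_{Y^1}\le\|h\|_{Y^1}$, the claim follows.
\end{proof}

\subsection{Construction of the potential}
By \cite[Proposition 3.1]{GW07} and its proof, there is a function $\phi$, equal to a radial function times $\sin2\theta$, such that $G\phi$ is a Schwartz function and
\[
\Lambda\phi=q .
\]
In the notation of \cite{GW07}, $G\phi=-w_\infty$. Let $\psi=\frac12\Delta^{-1}(G\phi)$. Then $\psi$, its derivatives and $\partial_\theta\psi$ are bounded, and $\Omega\phi+\psi=x_1x_2/4$. Hence $|\nabla^j\phi|\le C\jx^{4-j}$ for $j\le2$.

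From now on $\alpha$ is large, unless stated otherwise, and
\[
R=\alpha^{1/5}.
\]
Let $\chi(x)=\chi_0(|x|/R)$, where $0\le\chi_0\le1$ is smooth, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$. Put $\phi_R=\chi\phi$, and define $W$ and $\cL$ by \eqref{eq:W}. Let $G_W=\frac1{4\pi}e^{-W}$.

\begin{lemma}\label{lem:W}
The following hold with absolute constants, uniformly on $\R^2$ and for all $\lambda\in[0,1)$:
\begin{gather}
|\nabla^j\phi_R|\le C\jx^{4-j}\mathbf 1_{|x|\le2R},\qquad|\nabla^j(W-|x|^2/4)|\le CR^{-1-j}\mathbf 1_{|x|\le2R}\qquad(j\le2),\label{eq:W1}\\
\Lambda\phi_R-q=(1-\chi)(\partial_\theta\psi-q)+O(\alpha^{-2}),\label{eq:W2}\\
(Ax-\alpha K*G)\cdot\nabla W=\tfrac14|x|^2+\lambda(1-\chi)q+\lambda\chi\,\partial_\theta\psi+O(R^{-1}),\label{eq:W3}\\
Z:=\alpha L_\lambda G_W-\alpha^2(K*G_W)\cdot\nabla G_W=O(\jx^{11}G).\label{eq:W4}
\end{gather}
\end{lemma}
\begin{proof}
The bounds \eqref{eq:W1} are immediate. Since $\Omega\partial_\theta\phi=q-\partial_\theta\psi$, we have
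\[
\Lambda\phi_R=\chi(q-\partial_\theta\psi)+\partial_\theta\psi+\tfrac12\,x\cdot K*\big((1-\chi)G\phi\big).
\]
The last term is $O(e^{-R^2/5})$ by \eqref{eq:radial}, which gives \eqref{eq:W2}. For \eqref{eq:W3}, use $\frac12x\cdot Ax=\frac14|x|^2+\lambda q$ and $\alpha(K*G)\cdot\nabla W=\lambda\chi(q-\partial_\theta\psi)$.

For \eqref{eq:W4}, write $G_W=G\,(1-\frac\lambda\alpha\phi+\alpha^{-2}g)$. Since $\alpha\le|x|^5$ wherever $\chi\ne1$, we have $|\nabla^jg|\le C\jx^9$ for $j\le2$. Insert this into $Z$. The coefficient of $\alpha^2$ is $-(K*G)\cdot\nabla G=0$. The coefficient of $\alpha$ is $L_\lambda G+\lambda G\Lambda\phi=-\lambda qG+\lambda qG=0$. The remaining terms obey the stated bound, because all velocity fields in them are bounded by \eqref{eq:BS}.
\end{proof}

\section{Global convergence of solutions}\label{sec:conv}

\subsection{Splitting of the entropy production}
In this subsection and the next, $\lambda\in[0,1)$ is arbitrary and no constant depends on it. This will matter in Section \ref{sec:three}. For $\rho\in\cA_{\lambda,\alpha}$ we write
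\[
\delta=\rho-G,\qquad h=2\big(\sqrt{\rho/G}-1\big),\qquad\text{so that}\qquad\delta=Gh+\tfrac14Gh^2 .
\]
Then $\|\nabla h\|_Y^2=I$ and $\|h\|_Y^2=4\|\sqrt\rho-\sqrt G\|_2^2\le4H\le4I$. In particular $\|Gh^2\|_*\le CI$. We also have $Gh^2\le4|\delta|$. So if $\|\delta\|_*\le\eps\le1$, then
\begin{equation}\label{eq:h}
\|Gh^2\|_*\le C\sqrt{\eps I},\qquad\|\delta\|_*\le C\sqrt I .
\end{equation}

\begin{lemma}\label{lem:split}
Every $\rho\in\cA_{\lambda,\alpha}$ satisfies $\ddt\cL(\rho)=-I+\lambda\cR$, where
\[
\cR=\int\delta\,(\Lambda\phi_R-q)+\frac1\alpha\int\delta\,L_\lambda^*\phi_R+B_{\phi_R}(\delta,\delta).
\]
If $\|\delta\|_*\le\eps\le1$, then
\begin{equation}\label{eq:R}
|\cR|\le\cT_R(\rho)+C\sqrt I\,\|h_{\ne}\|_Y+C(\sqrt\eps+R^{-1})I+C\alpha^{-1}\sqrt I+C\alpha^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
The functions $\phi_R$ and $L_\lambda^*\phi_R$ are odd in $x_1$, so their integrals against $G$ vanish, as does that of $q$. Hence $\cL=H+\frac\lambda\alpha\int\phi_R\delta$, and the identity follows from \eqref{eq:H}, \eqref{eq:weak} and \eqref{eq:lin}.

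The function $(1-\chi)(\partial_\theta\psi-q)$ has zero angular average. By \eqref{eq:W2}, the first term of $\cR$ is therefore bounded by $(1+CR^{-2})\cT_R(\rho)+C\alpha^{-2}$. Here $\cT_R(\rho)\le CI+C\alpha^{-2}$, because $\rho\le2G+Gh^2$. By \eqref{eq:W1}, the second term is bounded by
\[
C\alpha^{-1}\big(\|h\|_Y+R^2\|Gh^2\|_*\big)\le C\alpha^{-1}\sqrt I+CR^{-1}I .
\]
For the third term, the bound on $\nabla^2\phi_R$ gives
\begin{equation}\label{eq:B}
|B_{\phi_R}(f,g)|\le C\|f\|_*\|g\|_* .
\end{equation}
The function $\delta_0=G(h-h_{\ne})$ is radial, so $B_{\phi_R}(\delta,\delta)=B_{\phi_R}(\delta-\delta_0,\delta+\delta_0)$. By \eqref{eq:h}, we have $\|\delta-\delta_0\|_*\le C\|h_{\ne}\|_Y+C\sqrt{\eps I}$ and $\|\delta+\delta_0\|_*\le C\sqrt I$.
\end{proof}

\subsection{Control of the remainder}
Apart from the tail, only the second term in \eqref{eq:R} competes with the dissipation. It becomes small after averaging in time.

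\begin{proposition}\label{prop:R}
For every $\eta>0$ there are $\tau,\eps,M>0$ with the following property. If $\alpha\ge M$, $\lambda\in[0,1)$, and $\rho\in\cA_{\lambda,\alpha}$ satisfies $\sup_t\|\rho(t)-G\|_*\le\eps$, then on every interval $J$ of length $\tau/\alpha$,
\[
\fint_J|\cR|\dd t\le\fint_J\big(\cT_R(\rho)+\eta I\big)\dd t+M\alpha^{-2}.
\]
\end{proposition}
\begin{proof}
Let $\tau$ be given by Lemma \ref{lem:av} for a number $\eta'$ to be chosen. Suppose that for each $k$ the claim fails with $\eps=1/k$ and $M=k$, for some $\alpha_k$, $\lambda_k$, $\rho_k$ and $J_k=[t_k,t_k+\tau/\alpha_k]$. Put $\sigma_k^2=\fint_{J_k}I$. By \eqref{eq:R},
\begin{equation}\label{eq:fail}
\eta\sigma_k^2+k\alpha_k^{-2}\le C\sigma_k\Big(\fint_{J_k}\|h_{\ne}\|_Y^2\Big)^{1/2}+o(1)\sigma_k^2+C\alpha_k^{-1}\sigma_k+C\alpha_k^{-2}.
\end{equation}
The right-hand side is at most $C\sigma_k^2+C\alpha_k^{-2}$, so $\alpha_k\sigma_k\to\infty$.

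In the variable $s=\alpha_k(t-t_k)$, equations \eqref{eq:weak} and \eqref{eq:lin} give, for $\varphi\in C_c^\infty$,
\[
\frac{\mathrm d}{\mathrm ds}\int\varphi\,\delta=\int\delta\,\Lambda\varphi+B_\varphi(\delta,\delta)+\frac1{\alpha_k}\int\rho_k\,L_{\lambda_k}^*\varphi .
\]
By \eqref{eq:h}, the last two terms are bounded by $C_\varphi(k^{-1}\sqrt I+\alpha_k^{-1})$, and $\|\delta-Gh\|_*\le C\sqrt{I/k}$. All these quantities are $o(\sigma_k)$ in $L^2(0,\tau)$. Moreover $\int x\delta=0$. Hence Lemma \ref{lem:av} applies to $h/(\sqrt5\sigma_k)$, with $\ell_k=\int\varphi\delta/(\sqrt5\sigma_k)$. Dividing \eqref{eq:fail} by $\sigma_k^2$, we get $\eta\le C\sqrt{\eta'}$ with an absolute constant $C$. This is false for small $\eta'$.
\end{proof}

\subsection{Decay of the corrected entropy}
We fix $\lambda_1<1$ again and let $\lambda\le\lambda_1$.

\begin{proposition}\label{prop:close}
There is $C_0$ such that for all large $\alpha$, all $\rho\in\cA_{\lambda,\alpha}$ and all $t$,
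\[
\alpha\|\rho(t)-G\|_1+\alpha\|\rho(t)-G\|_2\le C_0 .
\]
\end{proposition}
\begin{proof}
By \eqref{eq:W1},
\begin{equation}\label{eq:LH}
|\cL-H|\le C\alpha^{-1}\|h\|_Y+CR^{-1}\|h\|_Y^2\le\tfrac12H+C\alpha^{-2}.
\end{equation}
Proposition \ref{prop:select} and \eqref{eq:LSI} allow us to apply Proposition \ref{prop:R} with $\eta=b_1/2$. Put $\Theta(t)=\fint_t^{t+\tau/\alpha}\cL$. Using also \eqref{eq:tail} and $H\le I$, we obtain
\[
\Theta'(t)\le-\frac{b_1}2\fint_t^{t+\tau/\alpha}I+C\alpha^{-2}\le-\frac{b_1}3\Theta(t)+C\alpha^{-2}.
\]
Since $\Theta$ is bounded on $\R$, it follows that $\Theta\le C\alpha^{-2}$. So every interval of length $\tau/\alpha$ contains a time with $\cL\le C\alpha^{-2}$.

Next, \eqref{eq:R}, \eqref{eq:tail}, the bound $\|h_{\ne}\|_Y^2\le4H$ and Young's inequality give $\ddt\cL\le CH+C\alpha^{-2}$. By \eqref{eq:LH} and Gronwall's lemma, $H\le C\alpha^{-2}$ at all times. Finally, $\delta=(\sqrt\rho-\sqrt G)(\sqrt\rho+\sqrt G)$ and $\rho\le C_\infty$ imply $\|\delta\|_1+\|\delta\|_2\le C\sqrt H$.
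\end{proof}

\subsection{Contraction near the vortex}
The difference $\omega-\alpha G$ is now bounded, but it is not small. We treat it by a weighted energy estimate. Let $V$ be locally Lipschitz with $|\nabla V|\le C\jx$, let $U\in L^4+L^\infty$ be divergence-free, and let $\zeta=e^{V/2}z\in\Sigma$. Integration by parts gives
\begin{equation}\label{eq:id}
\int e^Vz\,(L_\lambda z-U\cdot\nabla z)=-\|\nabla\zeta\|_2^2+\int\Big[\frac12+\frac14|\nabla V|^2-\frac12(Ax-U)\cdot\nabla V\Big]\zeta^2 .
\end{equation}
The weight $e^W$ may grow too fast for the tails of our solutions, so we take
\[
V=\min\big\{W,\ b_1W+(1-b_1)R^2/8\big\}.
\]
Truncated and deformed Gaussian weights of a similar kind appear in \cite{G11,DG}. We have $\frac{b_1}4|x|^2-1\le V\le W$ and $|\nabla V|\le C\jx$. With \eqref{eq:BS}, this gives
\begin{equation}\label{eq:z}
\|z\|_*\le C\|\zeta\|_2,\qquad\|\zeta\|_4+\|K*z\|_\infty\le C\|\zeta\|_2^{1/2}\|\zeta\|_\Sigma^{1/2}.
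\end{equation}
Let $P$ be the bracket in \eqref{eq:id} for $U=\alpha K*G$. We have $\nabla V=\vartheta\nabla W$ with $\vartheta\in\{1,b_1\}$, and $\vartheta=b_1$ for $|x|\ge R$. By \eqref{eq:W1} and \eqref{eq:W3},
\[
P\le C-\frac{\vartheta}{16}|x|^2\quad(|x|\le R),\qquad P\le C+b_1\Big(\frac{b_1}{16}-\frac b4\Big)|x|^2\quad(|x|\ge R).
\]
Hence $P\le C-c|x|^2$ everywhere. Moreover, locally uniformly as $\alpha\to\infty$,
\begin{equation}\label{eq:P}
P=\frac12-\frac{|x|^2}{16}-\frac\lambda2\partial_\theta\psi+o(1).
\end{equation}

Let $\bar\omega$ be a Burgers vortex with circulation $\alpha$. It exists by \cite{M09b}, or by Lemma \ref{lem:degree} below. We consider functions $\omega$ with
\begin{equation}\label{eq:ball}
\|\omega-\alpha G\|_1+\|\omega-\alpha G\|_2\le C_0+1 .
\end{equation}
By Proposition \ref{prop:close}, $\bar\omega$ is one of them. The field $v=K*(\omega-\alpha G)$ satisfies $\|v\|_4\le C$. Define
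\[
Q_\omega(z)=\int e^Vz\,\big[L_\lambda z-(K*\omega)\cdot\nabla z-\alpha(K*z)\cdot\nabla G_W\big].
\]
Since $\alpha B_W=\lambda B_{\phi_R}$, identity \eqref{eq:id} gives
\begin{equation}\label{eq:Q}
\begin{split}
Q_\omega(z)={}&-\|\nabla\zeta\|_2^2+\int P\zeta^2+\frac12\int\zeta^2\,v\cdot\nabla V\\
&+\frac\lambda{4\pi}B_{\phi_R}(z,z)-\frac\alpha{4\pi}\int(1-e^{V-W})\,z\,(K*z)\cdot\nabla W .
\end{split}
\end{equation}
The last integrand vanishes for $|x|\le R/2$, so the last term is $O(\alpha e^{-cR^2})\|\zeta\|_\Sigma^2$. By \eqref{eq:B} and \eqref{eq:z}, the two terms before it are bounded by $C\|\zeta\|_2^{1/2}\|\zeta\|_\Sigma^{3/2}$. For large $\alpha$ we conclude that
\begin{equation}\label{eq:garding}
Q_\omega(z)\le-c\|\zeta\|_\Sigma^2+C\|\zeta\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:bar}
Let $\bar z=\bar\omega-\alpha G_W$ and $\bar\zeta=e^{V/2}\bar z$. Then $\|\bar\zeta\|_\Sigma\le C$ for all large $\alpha$.
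\end{lemma}
\begin{proof}
We have $\bar\zeta\in\Sigma$ by \eqref{eq:gauss}. The steady equation gives $Q_{\bar\omega}(\bar z)=-\int e^V\bar zZ$, and $\|e^{V/2}Z\|_2\le C$ by \eqref{eq:W4}. So \eqref{eq:garding} yields $\|\bar\zeta\|_\Sigma\le C+C\|\bar\zeta\|_2$. For every $r>0$ we have $\|\bar\zeta\|_2\le r^{-1}\|\bar\zeta\|_\Sigma+C_r\|\bar z\|_2$. Since $\|\bar z\|_2\le C_0+\alpha\|G-G_W\|_2\le C$, it suffices to take $r$ large.
\end{proof}

If $\omega$ solves \eqref{eq:main} and $z=\omega-\bar\omega$, then $\partial_tz=L_\lambda z-(K*\omega)\cdot\nabla z-(K*z)\cdot\nabla\bar\omega$. Therefore
\begin{equation}\label{eq:Qt}
\frac12\ddt\|\zeta\|_2^2=\widetilde Q_\omega(z):=Q_\omega(z)+\int\bar\zeta\,(K*z)\cdot\Big(\nabla\zeta+\frac12\zeta\nabla V\Big).
\end{equation}
The new term is bounded by $C\|\bar\zeta\|_2\|\zeta\|_2^{1/2}\|\zeta\|_\Sigma^{3/2}$, so $\widetilde Q_\omega$ also satisfies \eqref{eq:garding}.

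\begin{lemma}\label{lem:static}
There are $c_1,C_1>0$ such that for all large $\alpha$, all $\omega$ with \eqref{eq:ball}, and all $z$ with $\zeta\in\Sigma$ and $\int z=0$,
\[
\widetilde Q_\omega(z)\le-\tfrac34\|\zeta\|_2^2-c_1\|\zeta\|_\Sigma^2+C_1\|\zeta_{\ne}\|_2^2 .
\]
\end{lemma}
\begin{proof}
It suffices to prove $\widetilde Q_\omega(z)\le-\frac78\|\zeta\|_2^2+C\|\zeta_{\ne}\|_2^2$, and to take a convex combination with \eqref{eq:garding}. If this fails, there are sequences with $\alpha_k\to\infty$, $\|\zeta_k\|_2=1$ and $\widetilde Q_{\omega_k}(z_k)>-\frac78+k\|(\zeta_k)_{\ne}\|_2^2$. By \eqref{eq:garding}, $\zeta_k$ is bounded in $\Sigma$ and $(\zeta_k)_{\ne}\to0$ in $L^2$.

Along a subsequence, $\zeta_k$ converges to a radial function $\zeta$, weakly in $\Sigma$ and strongly in $L^2\cap L^4$. We may also assume that $v_k\rightharpoonup v$ in $L^4$ and, by Lemma \ref{lem:bar}, that $\bar\zeta_k$ converges in $L^2$. Since $V_k\to|x|^2/4$ in $C^1_{loc}$, the functions $z_k$ converge to $z=e^{-|x|^2/8}\zeta$ in $\|\cdot\|_*$ and in $L^4$. In particular $K*z_k\to K*z$ uniformly, and $\int z=0$.

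We pass to the limit in \eqref{eq:Q} and \eqref{eq:Qt}. The fields $\zeta_k^2\nabla V_k$ converge in $L^{4/3}$ to $\zeta^2x/2$. This is a gradient, so its integral against $v$ vanishes. Next, $B_{\phi_R}(z_k,z_k)\to0$ by \eqref{eq:B}, because $z$ is radial. The last term of \eqref{eq:Q} tends to zero. So does the last term of \eqref{eq:Qt}, since $K*z$ is parallel to $x^\perp$, while the weak limit $\nabla\zeta+\zeta x/4$ is parallel to $x$. Using $P\le C-c|x|^2$, \eqref{eq:P} and $\int\zeta^2\partial_\theta\psi=0$, we arrive at
\[
-\frac78\le-\int\Big[|\nabla\zeta|^2+\Big(\frac{|x|^2}{16}-\frac12\Big)\zeta^2\Big].
\]
The operator $-\Delta+\frac{|x|^2}{16}-\frac12$ has the eigenvalues $0,\frac12,1,\dots$. The first two eigenspaces are spanned by $e^{-|x|^2/8}$ and by $x_ie^{-|x|^2/8}$, and $\zeta$ is orthogonal to both. So the right-hand side is at most $-1$, a contradiction.
\end{proof}

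\begin{proposition}[Contraction]\label{prop:contr}
Let $\alpha$ be large. Let $\omega$ solve \eqref{eq:main} for $t\ge s$, with circulation $\alpha$ and $\int x\omega=0$. Assume that \eqref{eq:ball} holds for $t\ge s$ and that $e^{\mu|x|^2}(|\omega|+|\nabla\omega|)$ is bounded for some $\mu>b_1/8$. Then $\zeta=e^{V/2}(\omega-\bar\omega)$ satisfies
\begin{equation}\label{eq:contr}
\|\zeta(t)\|_2\le Ce^{-3(t-s)/4}\|\zeta(s)\|_2\qquad(t\ge s).
\end{equation}
\end{proposition}
\begin{proof}
Let $z=\omega-\bar\omega$, and define $h$ by $Gh=e^{-|x|^2/8}\zeta$. Then $\|h_{\ne}\|_Y^2=4\pi\|\zeta_{\ne}\|_2^2$, and $\|h\|_{Y^1}$ is comparable to $\|\zeta\|_\Sigma$. As $\alpha\to\infty$,
\[
\|z-Gh\|_*\le\big\|\jx^2(e^{-V/2}-e^{-|x|^2/8})\big\|_2\,\|\zeta\|_2=o(1)\|\zeta\|_2 .
\]
For $\varphi\in C_c^\infty$, \eqref{eq:weak} and \eqref{eq:lin} give
\[
\frac1\alpha\ddt\int\varphi z=\int z\,\Lambda\varphi+\frac1\alpha\int z\,L_\lambda^*\varphi+\frac1\alpha B_\varphi(z,\omega+\bar\omega-2\alpha G).
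\]
By \eqref{eq:ball}, the last two terms are bounded by $C_\varphi\alpha^{-1}\|\zeta\|_2$. Also $\int xz=0$. So for any sequence of such solutions with $\alpha\to\infty$, and any intervals of length $\tau/\alpha$, the rescaled and normalized functions $h$ satisfy the hypotheses of Lemma \ref{lem:av}. Taking $\eta$ small in that lemma, we find $\tau$ such that for all large $\alpha$,
\[
C_1\int_J\|\zeta_{\ne}\|_2^2\dd t\le c_1\int_J\|\zeta\|_\Sigma^2\dd t\qquad\text{whenever }J\subset[s,\infty),\ |J|=\tau/\alpha .
\]
By \eqref{eq:Qt} and Lemma \ref{lem:static}, the function $\Theta(t)=\fint_t^{t+\tau/\alpha}\|\zeta\|_2^2$ satisfies $\Theta'\le-\frac32\Theta$. Moreover $\ddt\|\zeta\|_2^2\le C\|\zeta\|_2^2$, so that $\Theta(s)\le C\|\zeta(s)\|_2^2$ and $\|\zeta(t+\tau/\alpha)\|_2^2\le C\Theta(t)$. This proves \eqref{eq:contr}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:global} and \ref{thm:rate}}
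\emph{Case} (i). Let $\rho\in\cA_{\lambda,\alpha}$. By Proposition \ref{prop:close}, estimate \eqref{eq:contr} applies to $\omega=\alpha\rho$ for every $s$. The norms $\|\zeta(s)\|_2$ are bounded by \eqref{eq:gauss}. Letting $s\to-\infty$ gives $\alpha\rho=\bar\omega$. So $\cA_{\lambda,\alpha}$ is a single point, and Theorem \ref{thm:global} follows from Lemma \ref{lem:limit}(a).

Now let $\omega_0$ be as in Theorem \ref{thm:rate}. The function $\omega(t,x+e^{-tA}x_0)$ solves \eqref{eq:main} and has vanishing first moments. It converges to $\bar\omega$ in $L^1$, and hence in $L^2$ by \eqref{eq:nash}. So it satisfies \eqref{eq:ball} for large $t$. Lemma \ref{lem:limit}(b), \eqref{eq:contr} and \eqref{eq:z} give the first estimate of Theorem \ref{thm:rate}. The remaining claims follow, because $b\le\frac12$ and $\|\bar\omega(\cdot-y)-\bar\omega\|_1$ is comparable to $|y|$ for small $y$.

\emph{Case} (ii). Let $\alpha_1$ belong to $\lambda_1=\frac14$. It remains to treat $0<\alpha\le\alpha_1$ and small $\lambda\le\frac14$. By \eqref{eq:H} and \eqref{eq:LSI}, $\ddt H\le-H+C\lambda(\sqrt H+H)$. Hence $H\le C\lambda^2$ and $\|\rho-G\|_1+\|\rho-G\|_2\le C\lambda$ on $\cA_{\lambda,\alpha}$.

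We repeat the energy estimate with $V=W=|x|^2/4$, which is allowed because $b/2>1/8$. Now $P=\frac12-\frac{|x|^2}{16}-\frac\lambda2q$, the second line of \eqref{eq:Q} is absent, and $Z=-\alpha\lambda qG$. If $\int z=0$ and $\int xz=0$, the spectral gap used in Lemma \ref{lem:static} gives
\[
Q_\omega(z)\le-\tfrac34\|\zeta\|_2^2-\big(c-C\lambda-C\|v\|_4\big)\|\zeta\|_\Sigma^2 .
\]
Applied to $\bar z=\bar\omega-\alpha G$, this shows $\|\bar\zeta\|_\Sigma\le C\lambda$. Then \eqref{eq:Qt} yields \eqref{eq:contr}, as long as $\lambda$ and $\|\omega-\alpha G\|_1+\|\omega-\alpha G\|_2$ stay below a fixed positive constant. We conclude as in case (i). \qed

\section{Coexistence of tubes and layers}\label{sec:three}
We continue one vortex from $\alpha=0$ and another from $\lambda=0$, and keep them apart by a priori estimates. At $\alpha=0$, equation \eqref{eq:rho} is the Ornstein--Uhlenbeck equation, so $\cS_{\lambda,0}=\{G_\lambda\}$ with $G_\lambda=\frac{\sqrt{ab}}{2\pi}e^{-x\cdot Ax/2}$. At $\lambda=0$, identity \eqref{eq:H} shows that $\cS_{0,\alpha}=\{G\}$.

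\subsection{The degree of the steady problem}
Fix $\lambda_*<1$ and $\alpha_*>0$, and let $b_*=(1-\lambda_*)/2$. Let $X$ be the Hilbert space with norm $\|e^{b_*|x|^2/4}\rho\|_\Sigma$, and let $X_1=\{\rho\in X:\int\rho=1\}$.

\begin{lemma}\label{lem:degree}
There is a continuous family of compact maps $\cF_{\lambda,\alpha}:X_1\to X_1$, for $(\lambda,\alpha)\in[0,\lambda_*]\times[0,\alpha_*]$, whose fixed point sets are $\cS_{\lambda,\alpha}$. These sets lie in a common open ball $\mathcal B\subset X_1$. The Leray--Schauder degree $\deg(\mathrm{id}-\cF_{\lambda,\alpha},\mathcal B,0)$ is a constant $d_*\in\{-1,1\}$.
\end{lemma}
\begin{proof}
Use \eqref{eq:id} with $V=b_*|x|^2/2$. For $U=0$, the bracket is at most $\frac12-\frac14b_*^2|x|^2$. By the Lax--Milgram theorem, $1-L_\lambda$ is an isomorphism from $X$ onto its dual $X'$ with respect to $L^2(e^V\dd x)$, and it depends continuously on $\lambda$. Put
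\[
\cF_{\lambda,\alpha}(\rho)=(1-L_\lambda)^{-1}\big[\rho-\alpha\nabla\cdot(\rho\,K*\rho)\big].
\]
This map preserves the integral. If $\rho_k$ converges weakly in $X$, then $e^{V/2}\rho_k$ converges in $L^2$ and $K*\rho_k$ converges uniformly, so the expression in square brackets converges in $X'$. Hence $\cF$ is continuous and compact, jointly in $(\lambda,\alpha,\rho)$.

By \eqref{eq:gauss}, elements of $\cS_{\lambda,\alpha}$ are fixed points. Conversely, a fixed point is a steady solution of \eqref{eq:rho} with $\Delta\rho\in L^2$. It is thus bounded, and belongs to $\cS_{\lambda,\alpha}$ by Lemma \ref{lem:limit}(a), or equals $G_\lambda$ if $\alpha=0$. For such $\rho$, identity \eqref{eq:id} with $U=\alpha K*\rho$ and $\zeta=e^{V/2}\rho$ gives
\[
\|\nabla\zeta\|_2^2+\int\Big(\frac{b_*^2}4|x|^2-C\alpha_*|x|-\frac12\Big)\zeta^2\le0 .
\]
Together with $\rho\le C_\infty$, this bounds $\rho$ in $X$. Finally, $\cF_{\lambda,0}$ is affine and has exactly one fixed point, so the degree is $\pm1$.
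\end{proof}

\subsection{A priori estimate for layers}
Let $\mathfrak s(\rho)=\sup_{x_2}|\int_\R\rho\dd x_1|$. This seminorm is continuous on $X$, since it is bounded by $\|\partial_2\rho\|_1$.

\begin{lemma}\label{lem:layer}
There is an absolute constant $C$ such that every $\rho\in\cS_{\lambda,\alpha}$ with $\mathfrak s=\mathfrak s(\rho)\le\frac12$ satisfies
\[
\mathfrak s\le\sqrt b+C\alpha^2\,\mathfrak s^2\log^2(1/\mathfrak s).
\]
\end{lemma}
\begin{proof}
Put $\gamma=\mathfrak s\log(1/\mathfrak s)$. The mass of $\rho$ in any disc of radius $r$ is at most $\min\{Cr^2,2\mathfrak sr,1\}$. Splitting at $r=\mathfrak s$ and $r=1/\mathfrak s$, we get
\begin{equation}\label{eq:pot}
\int\frac{\rho(y)}{|x-y|}\dd y\le\int_0^\infty\frac{\min\{Cr^2,2\mathfrak sr,1\}}{r^2}\dd r\le C\gamma .
\end{equation}
The steady equation reads $\nabla\cdot(\rho\nabla\log(\rho/G_\lambda))=\alpha\nabla\cdot(\rho\,K*\rho)$. Testing with $\log(\rho/G_\lambda)$ gives
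\[
\int\rho\,|\nabla\log(\rho/G_\lambda)|^2\le\alpha^2\|K*\rho\|_\infty^2\le C\alpha^2\gamma^2 .
\]
Let $\sigma(x_2)=\int_\R\rho\dd x_1$, and let $g(x_1)$ be the centered Gaussian density of variance $1/a\le2$. Apply the logarithmic Sobolev and Pinsker inequalities to $\rho(\cdot,x_2)/\sigma(x_2)$ relative to $g$, and integrate against $\sigma$. This yields $\|\rho-g\otimes\sigma\|_1\le C\alpha\gamma$. For the reflection $\rho^*(x)=\rho(-x_1,x_2)$, it follows that $\|\rho-\rho^*\|_1\le C\alpha\gamma$.

Integrating the steady equation over half-planes gives
\[
\sigma'+bx_2\sigma=\alpha j,\qquad j(x_2)=\int_\R\rho\,(K_2*\rho)\dd x_1 .
\]
Since $K_2$ is odd in $x_1$, replacing $\rho$ by $\rho^*$ changes the sign of $j$. Therefore
\[
2j=\int_\R\big[(\rho-\rho^*)\,K_2*\rho+\rho^*\,K_2*(\rho-\rho^*)\big]\dd x_1,
\]
and \eqref{eq:pot} gives $\|j\|_{L^1(\R)}\le C\gamma\|\rho-\rho^*\|_1\le C\alpha\gamma^2$. Solving the equation for $\sigma$ outward from $x_2=0$, we obtain
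\[
|\sigma(x_2)-\sigma(0)e^{-bx_2^2/2}|\le C\alpha^2\gamma^2 .
\]
As $\sigma$ has unit mass, $\sigma\le\sqrt b/2$ at some point with $|x_2|\le b^{-1/2}$. Hence $\sigma(0)\le\sqrt b+C\alpha^2\gamma^2$, and the claim follows.
\end{proof}

\subsection{A priori estimate for tubes}
Here the potential $W$ is used twice: in the entropy, to control the core, and as a test function, to show that very little vorticity escapes. Recall that $R=\alpha^{1/5}$, and put $N=R^2/4$.

\begin{lemma}\label{lem:tube}
Let $\alpha$ exceed a suitable absolute constant, and let $\log(1/b)\le2\alpha^{1/6}$. If $\rho\in\cS_{\lambda,\alpha}$ satisfies
\[
\|\rho-G\|_*\le\alpha^{-1/2}\qquad\text{and}\qquad\cT_R(\rho)\le e^{-N/10},
\]
then $\|\rho-G\|_*\le C/\alpha$ with an absolute constant $C$, and $\cT_R(\rho)\le e^{-N/9}$.
\end{lemma}
\begin{proof}
Since $\rho$ is steady, Lemma \ref{lem:split} gives $I=\lambda\cR$. Proposition \ref{prop:R} with $\eta=\frac12$ yields $I\le C\alpha^{-2}$, and the first claim follows from \eqref{eq:h}.

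We also have $\|\delta\|_4\le C\|G^{1/2}h\|_4\le C\sqrt I$. So $v=\alpha K*\delta$ satisfies $\|v\|_\infty\le C$. For $|x|\ge2R$, we split $\delta$ at radius $R$ and use \eqref{eq:BS} on the outer part to get
\[
|v(x)|\le\frac C{|x|}+C\alpha e^{-N/20}\le\frac C{|x|}+\sqrt b .
\]
Let $\cG=L_\lambda^*+(\alpha K*G+v)\cdot\nabla$. Note that $\frac14|x|^2+\lambda(1-\chi)q\ge\frac b2|x|^2$. By \eqref{eq:W1} and \eqref{eq:W3}, we have $|\nabla W|^2=W+O(1)$ and, with an absolute constant $C_2$,
\begin{equation}\label{eq:GW}
\cG W\le-W+C\jx\quad\text{for }|x|\le R,\qquad\cG W\le C_2R-bW\quad\text{on }\R^2 .
\end{equation}
Put $N_1=N/2+1$, $N_2=N+2C_2R/b$ and $k=2C_2R$. Define the Lipschitz function
\[
f(w)=\begin{cases}
(w-N/4)_+,&w\le N/4+1,\\
e^{(w-N/4-1)/2},&N/4+1\le w\le N_1,\\
e^{N/8}\big(\min\{w,N_2\}/N_1\big)^{-k},&w\ge N_1 .
\end{cases}
\]
Test the steady equation with $\Phi(W)$, where $\Phi'=f$. This gives
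\[
\int\rho\,\big[f'(W)|\nabla W|^2+f(W)\,\cG W\big]=0 .
\]
We estimate the bracket by \eqref{eq:GW}, noting that $W\le N_1$ implies $|x|\le R$.
\begin{itemize}
\item For $W\le N/4+1$, it is at most $CN$.
\item For $N/4+1<W<N_1$, it is at most $f(W)(-W/2+C\sqrt W)\le0$.
\item For $N_1<W<N_2$, it is at most $f(W)(-k/2+C_2R-bW)=-bWf(W)$.
\item For $W>N_2$, it is at most $f(W)(C_2R-bW)\le-\frac b2Wf(W)$.
\end{itemize}
Since $f\ge e^{N/8}N_2^{-k}$ on $[N_1,\infty)$, we obtain
\[
\cT_R(\rho)\le2\int_{W>N_1}W\rho\le CNb^{-1}N_2^k\,e^{-N/8}.
\]
The logarithm of $CNb^{-1}N_2^k$ is $O(\alpha^{1/5+1/6})=o(N)$. This proves the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}
Let $(\lambda_*,\alpha_*)$ be as in the theorem, with $\alpha_*>0$. If $\lambda_2$ is close to $1$, then $b_*$ is small and $\alpha_*$ is large. With $R$ and $N$ belonging to $\alpha_*$, define the open sets
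\begin{align*}
\cU_1&=\big\{\rho\in\mathcal B:\ \mathfrak s(\rho)<2\sqrt{b_*}\big\},\\
\cU_2&=\big\{\rho\in\mathcal B:\ \|\rho-G\|_*<\alpha_*^{-1/2},\ \cT_R(\rho)<e^{-N/10}\big\}.
\end{align*}
They are disjoint, as one sees by integrating $\rho$ over the strip $|x_2|<1$.

Let $\lambda=\lambda_*$ and $0\le\alpha\le\alpha_*$, so that $\alpha\le b_*^{-1/5}$. A fixed point on $\partial\cU_1$ would have $\mathfrak s=2\sqrt{b_*}$. Lemma \ref{lem:layer} would then give $1\le Cb_*^{1/10}\log^2(1/b_*)$, which is false for small $b_*$. At $\alpha=0$, the only fixed point is $G_{\lambda_*}$, and it lies in $\cU_1$. By homotopy invariance, the degree of $\mathrm{id}-\cF_{\lambda_*,\alpha_*}$ on $\cU_1$ is $d_*$.

Now let $\alpha=\alpha_*$ and $0\le\lambda\le\lambda_*$. Then $\log(1/b)\le2\alpha_*^{1/6}$, and Lemma \ref{lem:tube} excludes fixed points on $\partial\cU_2$. At $\lambda=0$, the only fixed point is $G$, and it lies in $\cU_2$. So the degree of $\mathrm{id}-\cF_{\lambda_*,\alpha_*}$ on $\cU_2$ is $d_*$ as well.

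By additivity, the degree on $\mathcal B\setminus(\overline{\cU_1}\cup\overline{\cU_2})$ is $d_*-2d_*\ne0$. Hence each of the three sets contains an element of $\cS_{\lambda_*,\alpha_*}$. The stated bounds follow from the definition of $\cU_1$ and from Lemma \ref{lem:tube}. \qed

\appendix
\section{Eigenvalues of the linearized transport operator}
The following fact was used in Lemma \ref{lem:av}. It is known, see \cite{IMM}, and \cite{LWZ} for quantitative resolvent bounds. We include a short proof by the classical argument for Rayleigh's equation.

\begin{lemma}\label{lem:eig}
The operator $\Lambda$ has no nonzero eigenvalue in the complexification of $Y$.
\end{lemma}
\begin{proof}
It suffices to consider $\Lambda h=in\mu h$, where $h$ lies in the angular mode $n\ne0$ and $\mu\in\R\setminus\{0\}$. Write $\frac12\Delta^{-1}(Gh)=g(r)e^{in\theta}$. Then $g\in H^2_{loc}(0,\infty)$ and $\int_0^\infty(|g'|^2+r^{-2}|g|^2)\,r\dd r<\infty$. The eigenvalue equation says $(\Omega-\mu)h=-ge^{in\theta}$, so
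\begin{equation}\label{eq:ray}
-g''-\frac{g'}r+\frac{n^2}{r^2}g=\frac G{2(\Omega-\mu)}\,g .
\end{equation}
We show that $g=0$. Note that $\Omega'<0$ on $(0,\infty)$.

If $\mu\ge\Omega(0)$, the coefficient on the right is negative, and testing with $r\bar g$ gives $g=0$.

Let $\mu<0$. The function $r\Omega$ is a positive solution of \eqref{eq:ray} for $n=1$ and $\mu=0$. Hence
\[
\int_0^\infty\big(|g'|^2+r^{-2}|g|^2\big)\,r\dd r\ge\int_0^\infty\frac G{2\Omega}|g|^2\,r\dd r .
\]
Since $\Omega-\mu>\Omega$, testing with $r\bar g$ again gives $g=0$.

In the remaining case, $\mu=\Omega(r_0)$ for some $r_0>0$. As $h$ is locally square integrable, $g(r_0)=0$. Testing on $(r_0,\infty)$, where the coefficient is negative, shows that $g=0$ there. So $g'(r_0)=0$ as well. On compact subsets of $(0,r_0]$, equation \eqref{eq:ray} now gives $|g''(r)|\le C\sup_{[r,r_0]}|g'|$, and Gronwall's lemma yields $g=0$.
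\end{proof}

\end{document}
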